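# Homotopy invariance for the homology of linear groups over regular rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a regular ring containing an infinite field. We prove that $GL_n(R)\to GL_n(R[t_1,\dots,t_m])$ induces an isomorphism on integral homology in degrees $q\le n-3$, and likewise for $SL_n$ and $PGL_n$. The range depends neither on $R$ nor on $m$. For such rings, this extends the known homotopy invariance of unstable $K_1$ and $K_2$ to all higher unstable $K$-groups. We also remove the hypothesis on the fundamental group from Wendt's theorem on reductive groups over $k[t]$.

## 1. Introduction

Throughout, $k$ is an infinite field, rings are commutative, and regular rings are Noetherian. Homology has integral coefficients unless others are shown.

### Previous results

The homotopy invariance problem asks when $H_q(G(R))\to H_q(G(R[t]))$ is an isomorphism.

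* **Fields.** Building on Soulé [So], Knudson [Kn] proved this for $R=k$, $G=SL_n$ and all $q$. Wendt [W1] extended it to connected reductive $k$-groups whose fundamental group has order invertible in $k$. Bravo [Br] proved an analogue for a nonconstant unitary group.
* **Degrees one and two.** For regular rings containing a field, the unstable $K_1$ of $GL_n$ is homotopy invariant for $n\ge3$, by Suslin [Su1], Vorst [Vo] and Popescu's theorem. The unstable $K_2$ is homotopy invariant for $n\ge5$, by Tulenbaev [Tu] and Lavrenov–Sinchuk–Voronetsky [LSV]. There are versions for other groups in [St] and [LSV].
* **The stable range.** Quillen's homotopy invariance of $K$-theory [Q1] and homological stability [vdK, NS, Sc] give invariance for $GL_n$ and $SL_n$ when $n$ is large compared with both $q$ and the stable rank of $R[t]$. These bounds grow with the dimension of $R$.
* **Counterexamples.** Over domains that are not fields, invariance fails in general for $H_1(SL_2)$ [KM] and for $H_2(SL_3)$ [W2].

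Because of these counterexamples, [W1] and [Br] remark that an extension to regular rings, or even to several variables, does not seem possible. We show that it is possible in all degrees up to $n-3$.

### New results

**Theorem A.** *Let $R$ be a regular $k$-algebra. Let $G$ be $GL_n$, $SL_n$, $PGL_n$, or any connected reductive $k$-group whose derived group has simply connected cover $SL_n$. Then*
$$H_q(G(R))\longrightarrow H_q\big(G(R[t_1,\dots,t_m])\big)$$
*is an isomorphism for all $m$ and all $q\le n-3$. The same holds for the elementary group $E_n$.*

To my knowledge, for $q\ge3$ no range independent of the dimension was known, even for polynomial rings over a field. The counterexamples above show that $n-3$ cannot be replaced by $n-1$. We do not decide the remaining case $q=n-2$, and we do not treat finite base fields.

For $n\ge3$ put $K_{q,n}(R)=\pi_q\,BGL_n(R)^+$, the plus construction being taken with respect to $E_n(R)$. Let $R[\Delta^\bullet]$ be the usual simplicial polynomial ring.

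**Corollary B.** *Let $1\le q\le n-3$.*

1. *For every $m$, $H_q(GL_n(k[t_1,\dots,t_m]))\cong H_q(GL_\infty(k))$. Thus homological stability holds in a range independent of $m$.*
2. *For every regular $k$-algebra $R$,*
$$K_{q,n}(R[t])\cong K_{q,n}(R)\cong\pi_{q-1}\,GL_n(R[\Delta^\bullet]).$$

For smooth $R$, the last group is the motivic homotopy group $[S^{q-1}\wedge(\operatorname{Spec}R)_+,GL_n]_{\mathbb A^1}$ by [AHW]. For $q=2$ our bound is the bound $n\ge5$ of [LSV].

A lemma used for Theorem A also gives the following complement.

**Theorem C.** *For every connected reductive $k$-group $G$, the map $H_*(G(k))\to H_*(G(k[t]))$ is an isomorphism. No condition on the fundamental group is needed.*

### Method

Section 3 shows that a polynomial homotopy of a finite configuration of frames can be replaced by finitely many moves, each fixing one of two prescribed sets of vectors. Section 4 deduces that the complex of frames over a ring of piecewise polynomial paths in $R$ is acyclic in a range independent of $R$. Section 5 shows that a group of based paths in $SL_n(R)$ is therefore acyclic through degree $n-3$. Theorem A then follows formally.

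## 2. Results used

Besides standard homological algebra and algebraic geometry, we use the following.

**(F1)** (Popescu [Po].) A regular ring containing a perfect field $k_0$ is a filtered colimit of smooth $k_0$-algebras.

**(F2)** (Lindel [Li], Popescu; see [La].) If $R$ is regular and contains a field, every finitely generated projective $R[t]$-module is extended from $R$.

**(F3)** (Lindel, Ojanguren, Gabber.) Let $S$ be a local ring of a smooth variety over an infinite field $k$, and let $h\in S$ be a nonzero squarefree nonunit. There are a local ring $S_0$ of an affine space over $k$ and a flat local $k$-homomorphism $S_0\to S$ such that, after multiplying $h$ by a unit, $h\in S_0$ and $S_0/hS_0\cong S/hS$.

Indeed, [CHK, Theorem 3.1.1] gives an essentially étale $S_0\to S$ with $S_0\to S/hS$ surjective. Let $I$ be the kernel. The essentially étale local map $S_0/I\to S/IS$ has a retraction, so it is bijective. Hence $IS=hS$, and $I$ is principal by faithful flatness.

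**(F4)** (Quillen [Q1].) For regular $R$, $K_*(R)\cong K_*(R[t])$. Also, $K$-theory commutes with filtered colimits.

**(F5)** (Suslin [Su2].) Let $I$ be a nonunital ring with $\operatorname{Tor}_i^{\mathbb Z\ltimes I}(\mathbb Z,\mathbb Z)=0$ for all $i>0$. Then $I$ satisfies excision: $K_*(\mathbb Z\ltimes I,I)\cong K_*(E,I)$ for every ring $E$ containing $I$ as an ideal.

**(F6)** (Vorst [Vo] with (F1); see [St, Theorem 1.3].) If $R$ is regular and contains a field, then $GL_n(R[t])=GL_n(R)E_n(R[t])$ for $n\ge3$.

Fact (F6) is needed only for the assertions about $E_n$ and $K_{q,n}$.

## 3. Moving configurations of frames

A *frame* in $E^n$ is a finite family of vectors that is linearly independent over every residue field of $E$. Equivalently, its exterior product is unimodular.

Fix $n$, disjoint finite sets $V$ and $W$, and a family $\mathcal F$ of subsets of $V\cup W$. Assume that $\mathcal F$ is closed under taking subsets and that
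$$|\tau|\le n-2\qquad(\tau\in\mathcal F).$$
Let $U(E)$ be the set of maps $\gamma:V\cup W\to E^n$ whose restriction to each $\tau\in\mathcal F$ is a frame. We write $\gamma=(\alpha,\beta)$, where $\alpha=\gamma|_V$ and $\beta=\gamma|_W$. The functor $U$ is an open subscheme of $\mathbb A^d_{\mathbb Z}$, where $d=n|V\cup W|$. Over every field, its complement $Z$ has codimension at least $3$.

Two points of $U(E)$ are *adjacent* if they have the same $\alpha$ or the same $\beta$. For $x\in E$, write $\gamma\sim_x\gamma'$ if there is a finite chain of adjacent points of $U(E)$ from $\gamma$ to $\gamma'$, all congruent modulo $x$. Ring homomorphisms preserve such chains.

**Theorem 3.1.** *If $R$ is a regular ring containing an infinite field and $\gamma\in U(R[t])$, then $\gamma(t)\sim_t\gamma(0)$.*

Call $\gamma\in U(R[t])$ *movable* if $\gamma(t+x)\sim_x\gamma(t)$ in $U(R[t,x])$. We will repeatedly use the following consequence of the openness of $U$.

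$(*)$ A point of $E^d$ lies in $U(E)$ if its images lie in $U(E[1/s])$ and $U(E/sE)$ for some $s\in E$.

### Monic configurations

Order $V\cup W$. For $\gamma\in U(R[t])$ and $\tau\in\mathcal F$, put
$$\omega_\tau(t)=\bigwedge_{v\in\tau}\gamma(v)\in\Big(\bigwedge\nolimits^{|\tau|}R^n\Big)[t].$$
Call $\gamma$ *monic* if every $\omega_\tau$ has a unimodular leading coefficient.

**Lemma 3.2.** *Over a local $k$-algebra $R$, every monic $\gamma=(\alpha,\beta)$ is movable.*

*Proof.* Let $\kappa$ be the residue field. Choose $M\ge1$ bounding the degrees of the $\alpha(v)$. Let $\mathcal M$ be the set of monomials in $t,x$ that have degree at most $M$ and are divisible by $x$. For $u=(u_{v,\mu})\in(R^n)^{V\times\mathcal M}$ put
$$\alpha_u(v)=\alpha(v)(t)+\sum_{\mu\in\mathcal M}\mu\,u_{v,\mu}.$$

*Claim.* There is a dense open subset $\Omega$ of the affine space of parameters over $\kappa$ such that $(\alpha_u,\beta(t))\in U(R[t,x])$ whenever the reduction $\bar u$ lies in $\Omega$.

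Assume the claim. The involution $\theta:t\mapsto t+x,\ x\mapsto-x$ preserves degrees and is the identity modulo $x$. So it permutes the $\alpha_u$, acting on $u$ by an affine automorphism over $R$. As $\kappa$ is infinite, we can choose $u$ so that the claim applies to both $\alpha_u$ and $\theta\alpha_u$. The required chain is then
$$(\alpha(t),\beta(t)),\quad(\alpha_u,\beta(t)),\quad(\alpha_u,\beta(t+x)),\quad(\alpha(t+x),\beta(t+x)).$$

To prove the claim it suffices to treat one nonempty $\tau\in\mathcal F$, say of size $q$. Let $L=R^n\oplus R^{V\times\mathcal M}$, with basis $e_{v,\mu}$ in the second summand. Put
$$\tilde\gamma(v)=\alpha(v)(t)+\sum_\mu\mu\,e_{v,\mu}\quad(v\in V),\qquad\tilde\gamma(w)=\beta(w)(t)\quad(w\in W).$$
Let $\pi_u:L\to R^n$ be the identity on $R^n$ and send $e_{v,\mu}$ to $u_{v,\mu}$. Then $\tilde\gamma|_\tau$ is a frame, and $\pi_u\tilde\gamma=(\alpha_u,\beta(t))$. We will compactify the family of subspaces spanned by $\tilde\gamma|_\tau$ and then project generically.

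Expand $\bigwedge_{v\in\tau}\tilde\gamma(v)$. There is one term for each index $j$ consisting of a subset $\sigma\subseteq\tau\cap V$ and monomials $(\mu_v)_{v\in\sigma}$. Up to sign, this term is
$$m_j\,\omega_j(t)\wedge\bigwedge_{v\in\sigma}e_{v,\mu_v},\qquad m_j=\prod_{v\in\sigma}\mu_v,\quad\omega_j=\omega_{\tau\setminus\sigma}.$$
These terms lie in distinct summands of the standard direct sum decomposition of $\bigwedge^qL$. Write $\omega_j=\sum_{a=0}^{d_j}\omega_{j,a}t^a$, with $\omega_{j,d_j}$ unimodular.

The monomials $y_{j,a}=m_jt^a$, for $0\le a\le d_j$, include $1$. They therefore define a morphism from $\mathbb A^2_k$ to a projective space. Let $Y$ be the closure of its image, so $\dim Y\le2$. Our exterior product is the value on these monomials of the linear expression
$$\ell(y)=\sum_j\pm\Big(\sum_ay_{j,a}\,\omega_{j,a}\Big)\wedge\bigwedge_{v\in\sigma}e_{v,\mu_v}.$$

This expression has no zero on $Y_R$. Indeed, at a geometric point of $Y_R$, each block $(y_{j,a})_a$ lies on the cone over the rational normal curve. So it has the form $(c\,\xi^a\eta^{d_j-a})_a$ with $(\xi,\eta)\ne(0,0)$, and $c\ne0$ for at least one $j$. The corresponding component of $\ell$ is $\pm c\sum_a\omega_{j,a}\xi^a\eta^{d_j-a}$. If $\eta\ne0$, it is nonzero because $\omega_j(t)$ is unimodular. If $\eta=0$, it is nonzero because $\omega_{j,d_j}$ is unimodular.

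Thus $\ell$ defines a morphism $Y_R\to\mathbb P(\bigwedge^qL)$, where $\mathbb P$ denotes the space of lines. Let $Y'\subseteq Y_R$ be the preimage of the Grassmannian, and let $\mathcal S\subseteq L\otimes\mathcal O_{Y'}$ be the pullback of the tautological bundle. The morphism $\mathbb A^2_R\to Y_R$ factors through $Y'$, and $\mathcal S$ pulls back to the span of $\tilde\gamma|_\tau$. The image $T$ of $\mathbb P(\mathcal S)$ in $\mathbb P(L)$ is closed, and
$$\dim T_\kappa\le2+(q-1)\le n-1.$$

For a geometric point $z$ of $\mathbb P(L)_\kappa$, the equation $\pi_u(z)=0$ has either no solutions $u$ or an affine space of solutions of codimension $n$. By a dimension count, $\mathbb P(\ker\pi_{\bar u})$ misses $T_\kappa$ for $\bar u$ in a dense open set. For such $u$, the closed subset $T\cap\mathbb P(\ker\pi_u)$ of $\mathbb P(L)$ has empty closed fibre. By properness it is empty. Hence $\pi_u\tilde\gamma|_\tau$ is a frame. ∎

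### Polynomial rings

The next lemma is the patching argument of Quillen [Q2] and Vaserstein, in our setting.

**Lemma 3.3.** *Let $R$ be a domain. If $\gamma\in U(R[t])$ is movable over $R_{\mathfrak p}$ for every maximal ideal $\mathfrak p$, then $\gamma(t)\sim_t\gamma(0)$.*

*Proof.* Let $J=\{s\in R:\gamma(t+sx)\sim_x\gamma(t)\}$. The substitutions $x\mapsto rx$ and $t\mapsto t+s'x$ show that $J$ is an ideal.

Fix $\mathfrak p$. A chain $\gamma_j(t,x)$ showing movability over $R_{\mathfrak p}$ already lies in $U(R_s[t,x])$ for some $s\notin\mathfrak p$. Each $\gamma_j$ is congruent to $\gamma(t)$ modulo $x$. For large $M$, therefore, each $\gamma_j(t,s^Mx)$ has coefficients in $R$ and is congruent to $\gamma(t)$ modulo $sx$. By $(*)$ it lies in $U(R[t,x])$. So $s^M\in J$.

It follows that $1\in J$. Now substitute $(t,x)\mapsto(0,t)$. ∎

**Lemma 3.4.** *Theorem 3.1 holds for $R=k[s_1,\dots,s_m]$.*

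*Proof.* For $c\in k^m$, let $\theta$ be the automorphism of $R[t]$ given by $s_i\mapsto s_i+c_it$ and $t\mapsto t$. Regard $\gamma_0=\gamma(0)$ as a point of $U(R[t])$. Choose $c$ so that the top homogeneous parts of all the $\omega_\tau$, for both $\gamma$ and $\gamma_0$, are nonzero at $(s,t)=(c,1)$.

Then $\theta\gamma$ and $\theta\gamma_0$ are monic, and they have the same value at $t=0$. Lemmas 3.2 and 3.3 give $\theta\gamma\sim_t\theta\gamma_0$. Apply $\theta^{-1}$. ∎

### Regular rings

**Lemma 3.5.** *Let $S$ be a local ring of a smooth $k$-variety, and let $\gamma\in U(S[t])$. Then $\gamma=\Phi(\lambda)$ for some $k$-morphism $\Phi:\mathbb A^m_k\to U_k$ and some $\lambda\in S[t]^m$.*

*Proof.* We may assume that $Z\subset\mathbb A^d_k$ is nonempty.

*Step 1: we may assume $\gamma(0)\in U(k)$.* We use the shears of Gromov [Gr] and Winkelmann [Wi]. Let $\bar z\in U(\kappa)$ be the reduction of $z=\gamma(0)$ to the residue field. Choose a basis $u_1,\dots,u_d$ of $k^d$ such that, for each $j$,

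* the point $[u_j]$ at infinity is not in the projective closure of $Z$, and
* the line through $\bar z$ with direction $u_j$ misses $Z_\kappa$.

This is possible because the excluded directions lie in a proper closed subset of $\mathbb P^{d-1}_\kappa$ and $k$ is infinite.

Projection along $u_j$ is finite on $Z$, so the image of $Z$ is closed. Hence there is a polynomial $f_j$ over $k$ that is invariant under translation along $u_j$, vanishes on $Z$, and satisfies $f_j(\bar z)\ne0$. The shears $w\mapsto w+af_j(w)u_j$ form a $\mathbb G_a$-action. It fixes $Z$ pointwise and so preserves $U_k$.

Use coordinates with respect to the $u_j$. Choose $c\in k^d$ with
$$f_j(c_1,\dots,c_{j-1},\bar z_j,\dots,\bar z_d)\ne0\qquad\text{for all }j.$$
These polynomials in $c$ are nonzero, as one sees at $c=\bar z$, so such a $c$ exists. Successive shears with parameters in $S$ now change the coordinates of $z$ into those of $c$. The inverse shears are $k$-morphisms $\mathbb A^1\times U_k\to U_k$. So it suffices to prove the lemma for the transformed $\gamma$, and we assume $\gamma(0)=c\in U(k)$.

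For a $k$-algebra $E$, say that $\delta\in U(E[t])$ is *parametrized over $E$* if $\delta=\Psi(b,t)$ for some $b\in E^r$ and some $k$-morphism $\Psi:\mathbb A^r\times\mathbb A^1\to U_k$ with $\Psi(-,0)=c$. This property is preserved by homomorphisms of $k$-algebras. We show that $\gamma$ is parametrized over $S$.

*Step 2: if $E$ is a localization of a polynomial ring $P$ over $k$, every $\delta\in U(E[t])$ with $\delta(0)=c$ is parametrized over $E$.* This is Roitman's dilation trick [Ro]. We have $\delta\in U(P_f[t])$ for some $f\in P$ invertible in $E$. For large $M$, the point $\delta'(t)=\delta(f^Mt)$ lies in $c+fP[t]^d$. By $(*)$ it lies in $U(P[t])$, so it is a morphism from an affine space to $U_k$. Now $\delta(t)=\delta'(f^{-M}t)$. Take for $b$ the variables of $P$ together with $f^{-M}$.

*Step 3: $\gamma$ is parametrized over $F=\operatorname{Frac}S$.* The extension $F/k$ is finitely generated and separable. By the primitive element theorem, $F=O/\pi O$ for a discrete valuation ring $O=k(s_1,\dots,s_e)[w]_{(\pi)}$. Lift $\gamma$ to $\gamma_1\in O[t]^d$ with $\gamma_1(0)=c$, and consider
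$$\delta=\gamma_1+\pi tu,\qquad u\in k^d.$$
Over $K=\operatorname{Frac}O$, those $u$ for which $\delta$ meets $Z$ lie in the image of
$$Z_K\times\mathbb G_m\to\mathbb A^d_K,\qquad(z',t)\mapsto\frac{z'-\gamma_1(t)}{\pi t}.$$
This image has dimension less than $d$, so some $u\in k^d$ avoids it. Then $\delta\in U(O[t])$ by $(*)$. Apply Step 2 and reduce modulo $\pi$.

*Step 4: descent, following Lindel's strategy.* By Step 3, $\gamma=\Psi(b,t)$ with $b\in S_h^r$ for a nonzero $h\in S$. We may take $h$ squarefree, since $S$ is factorial. If $h$ is a unit, we are done. Otherwise choose $S_0$ as in (F3). Then $S_0/h^M\cong S/h^M$ for all $M$, and hence
$$S_h=(S_0)_h+h^MS,\qquad S\cap(S_0)_h=S_0.$$
Let $X=(X_1,\dots,X_r)$ be variables. Choose $M$ so large that
$$\Psi(b+h^MX,t)-\Psi(b,t)\in hS[X,t]^d.$$
Write $b=b_0+h^Mb_1$ with $b_0\in(S_0)_h^r$ and $b_1\in S^r$, and put
$$\delta(X,t)=\Psi(b_0+h^MX,t)=\Psi\big(b+h^M(X-b_1),t\big).$$

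The second expression shows that $\delta$ has coefficients in $S$ and is congruent to $\gamma$ modulo $h$. So $\delta\in U(S[X,t])$ by $(*)$. The first expression shows that its coefficients lie in $(S_0)_h$, hence in $S_0$. By faithful flatness, $\delta\in U(S_0[X,t])$.

Since $\delta(X,0)=c$, Step 2 shows that $\delta$ is parametrized over $S_0[X]$. Substituting $X=b_1$ shows that $\gamma$ is parametrized over $S$. ∎

*Proof of Theorem 3.1.* A regular ring is a finite product of domains, and we can make moves on one factor at a time. By Lemma 3.3, it therefore suffices to show that $\gamma$ is movable when $R$ is local.

We first descend $\gamma$ to a local ring $S$ of a smooth variety over some infinite field. If $R$ contains an infinite perfect field, this follows from (F1). Otherwise $R$ contains a field $\mathbb F_p(a)$ with $a$ transcendental. By (F1), $\gamma$ and $a$ come from a local ring $S$ of a smooth $\mathbb F_p$-variety, through a local homomorphism $S\to R$. The residue field of $S$ is finitely generated and transcendental over $\mathbb F_p$, hence imperfect. Choose $w\in S$ whose residue is not a $p$-th power. This residue is transcendental and has nonzero differential. So $w$ defines a morphism to $\mathbb A^1$ that is smooth at our point and sends it to the generic point. Thus $S$ is a local ring of a smooth variety over $\mathbb F_p(w)$.

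Neither $U$ nor movability refers to a base field, so we may call this infinite field $k$ and work over $S$. Write $\gamma=\Phi(\lambda(t))$ as in Lemma 3.5. For tuples of variables $X$ and $X'$, Lemma 3.4 gives
$$\Phi(X+xX')\sim_x\Phi(X)\qquad\text{in }U(k[X,X'][x]).$$
Substitute $X=\lambda(t)$ and $X'=(\lambda(t+x)-\lambda(t))/x$. This gives $\gamma(t+x)\sim_x\gamma(t)$. ∎

## 4. A ring of paths and its frames

Fix a nonzero regular $k$-algebra $R$, and put
$$\Lambda=\bigcup_{j\ge0}R[y^{1/2^j}].$$
For $f\in\Lambda$, define $f(0)$ and $f(1)$ by sending all the $y^{1/2^j}$ to $0$ and to $1$, respectively. Let
$$A=\{(f_1,f_2,\dots):f_j\in\Lambda,\ \ f_j(0)=f_{j+1}(1),\ \ f_j\in k\text{ for }j\gg0\}.$$
One can view an element as a path that starts in $k$ and ends at $f_1(1)\in R$. Taking the eventual value of the $f_j$ gives a retraction $A\to k$.

Let $A_r$ be the subring on which $f_j\in k$ for $j>r$. Then $A_0=k$ and $A=\bigcup A_r$. Separating off $f_1$ gives
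$$A_r=\Lambda\times_RA_{r-1}.$$
The surjections $A_r\to A_{r-1}$ and $\Lambda\to R$ in this square have the same kernel, $\mathfrak m=\{f:f(0)=0\}$.

**Lemma 4.1.**

1. *$K_i(k)\to K_i(A)$ is an isomorphism for $i\ge1$.*
2. *A family of vectors over $A$ is a frame if and only if all its components are frames over $\Lambda$.*
3. *$GL_n(A)$ acts transitively on the frames of any given length in $A^n$.*

*Proof.* (1) Put $\tilde{\mathfrak m}=\mathbb Z\ltimes\mathfrak m$ and $y_j=y^{1/2^j}$. Form the direct system of copies of $\tilde{\mathfrak m}$ whose $j$-th transition map is multiplication by $y_{j+1}$. Map the $j$-th copy to $\mathfrak m$ by multiplication by $y_j$. The induced map from the colimit is surjective. It is injective because $ay_j=0$ implies $ay_{j+1}=0$, as $y_{j+1}$ is a nonzerodivisor in $\Lambda$.

So $\mathfrak m$ is flat over $\tilde{\mathfrak m}$. Also $\mathfrak m^2=\mathfrak m$. Hence (F5) applies and gives $K_*(A_r,\mathfrak m)\cong K_*(\Lambda,\mathfrak m)$, which vanishes by (F4). Use induction on $r$ and pass to the colimit.

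(2) Suppose that an ideal $I\subseteq A_r$ generates the unit ideal in both $\Lambda$ and $A_{r-1}$. Then $I\supseteq I\mathfrak m=\mathfrak m$ and $I+\mathfrak m=A_r$, so $I=A_r$. Apply this inductively to the ideal of maximal minors.

(3) Let $\sigma=(\sigma_j)$ be a frame over $A_r$, with eventual value $\sigma_\infty$ over $k$. Each $\sigma_j$ is a frame over some polynomial ring $R[y_i]$, and its cokernel is extended from $R$ by (F2). So $\sigma_j=g_j\sigma_j(0)$ for some $g_j\in GL_n(\Lambda)$. Replacing $g_j$ by $g_jg_j(0)^{-1}$, we may assume $g_j(0)=1$.

Put $h_j=1$ for $j>r$, and $h_j=g_jh_{j+1}(1)$ for $j\le r$. Then $h=(h_j)\in GL_n(A)$ and $\sigma=h\sigma_\infty$. Finally, $GL_n(k)$ is transitive on frames of a given length over $k$. ∎

**Lemma 4.2.** *For any $U$ as in Section 3, every $\gamma\in U(A)$ is joined to a point of $U(k)$ by a finite chain of adjacent points of $U(A)$.*

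*Proof.* Let $\gamma=(\gamma_j)\in U(A_r)$. Put $\gamma^{(0)}=\gamma$. For $j\ge1$, obtain $\gamma^{(j)}$ by replacing the first $j$ components of $\gamma$ by the constant $\gamma_j(0)$. Then $\gamma^{(r)}\in U(k)$.

By Theorem 3.1, there is a chain in $U(\Lambda)$ from $\gamma_j$ to $\gamma_j(0)$ whose members $\delta$ all satisfy $\delta(0)=\gamma_j(0)$. The points
$$(\delta(1),\dots,\delta(1),\ \delta,\ \gamma_{j+1},\gamma_{j+2},\dots),$$
with $\delta$ in position $j$, lie in $U(A)$ by Lemma 4.1(2). They form a chain from $\gamma^{(j-1)}$ to $\gamma^{(j)}$. ∎

Call a sequence in $A^n\oplus A^a$ *admissible* if its projection to $A^n$ is a frame. Let $C_p(n,a)$ be the free abelian group on admissible sequences of length $p\ge0$. The differential $\partial$ is the alternating sum of the omissions of one vector. In particular $C_0=\mathbb Z$.

**Theorem 4.3.** *$H_p(C_*(n,a))=0$ for $p\le n-3$ and all $a\ge0$.*

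*Proof.* We use induction on $p$, for all $n$ and $a$ at once. The case $p=0$ is clear. Let $z\in C_p(n,a)$ be a cycle, where $1\le p\le n-3$.

*A dual cycle.* Let $D_{i,j}$ be free on the pairs $(\sigma,\rho)$ of sequences of lengths $i,j$ whose concatenation is admissible. There are commuting differentials $\partial'$ and $\partial''$, acting on $\sigma$ and $\rho$. By Lemma 4.1(3), the complex $(D_{i,*},\partial'')$ is a direct sum of copies of $C_*(n-i,a+i)$. By induction, it is exact in degree $p-i$ for $1\le i\le p$.

Regard $z$ as an element of $D_{p,0}$. We can successively choose $c_j\in D_{p+1-j,j}$, for $1\le j\le p$, such that
$$\partial''c_1=z,\qquad\partial''c_{j+1}=\partial'c_j.$$
Indeed, each right side is killed by $\partial''$, because $\partial'z=0$ and $\partial'\partial'=0$. Put $z'=\partial'c_p\in D_{0,p}=C_p(n,a)$.

Concatenation $\mu:D_{i,j}\to C_{i+j}(n,a)$ satisfies $\partial\mu=\mu\partial'+(-1)^i\mu\partial''$. So a signed sum of the $\mu(c_j)$ has boundary $z-\varepsilon z'$, for a sign $\varepsilon$ depending only on $p$.

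*Moving the cycle.* Consider the finitely many pairs $(\sigma,\rho)$ occurring in the $c_j$. Let $V$ be the set of vectors occurring in the $\sigma$'s, and let $W$ be a disjoint copy of the set of vectors occurring in the $\rho$'s. Let $\mathcal F$ consist of the sets $\sigma\sqcup\rho$ and their subsets. They have at most $p+1\le n-2$ elements, so these data define a scheme $U$ as in Section 3.

Let $(\alpha,\beta):V\sqcup W\to A^n\oplus A^a$ be any map whose projection to $A^n$ lies in $U(A)$. Substituting it into the $c_j$ gives admissible chains satisfying the same identities. Hence
$$[\alpha(z)]=\varepsilon[\beta(z')]\qquad\text{in }H_p(C_*(n,a)).$$
The left side depends only on $\alpha$, and the right side only on $\beta$. The class is therefore unchanged when we alter just one of them.

Start with the inclusion maps, and apply Lemma 4.2 while leaving the $A^a$-coordinates fixed. We find that $z$ is homologous to a cycle $\alpha(z)$ all of whose vectors project into $k^n$. As $p<n$ and $k$ is infinite, some vector of $k^n$ lies outside the spans of the finitely many projected frames in $\alpha(z)$. Prefixing this vector to each sequence gives a chain with boundary $\alpha(z)$. ∎

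## 5. The homology of the path group

Fix $n\ge3$, and let $D=\{\lambda^n:\lambda\in k^\times\}$. For a $k$-algebra $E$ and $1\le m\le\infty$, put
$$\Gamma_m(E)=\{g\in GL_m(E):\det g\in D\}.$$
We abbreviate $\Gamma_m(A)$ to $\Gamma_m$. The next two proofs follow Nesterenko–Suslin [NS]. The use of powers of units is as in Schlichting [Sc].

**Lemma 5.1.** *For $0\le p<m$, the group $\Gamma_m$ is transitive on frames of length $p$. The inclusion of $\Gamma_{m-p}$ in the stabilizer of $(e_{m-p+1},\dots,e_m)$ is a homology isomorphism.*

*Proof.* Transitivity follows from Lemma 4.1(3), after correcting the determinant on an unused basis vector.

The stabilizer is $M\rtimes\Gamma_{m-p}$, where $M$ is the $k$-vector space of $p\times(m-p)$ matrices over $A$. The scalars $\lambda\in D$ form a central subgroup of $\Gamma_{m-p}$, and $\lambda$ acts on $M$ by $\lambda^{-1}$. By the Hochschild–Serre spectral sequences, it suffices to show that
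$$H_*(D;H_j(M;\mathbb F))=0$$
for $j>0$ and every prime field $\mathbb F$.

If $\operatorname{char}\mathbb F\ne\operatorname{char}k$, then $H_j(M;\mathbb F)=0$. Otherwise $H_*(M;\mathbb F)$ has the usual description by exterior and divided powers. It shows that $H_j(M;\mathbb F)$ has a finite filtration whose quotients are $D$-equivariant subquotients of the tensor powers $M^{\otimes r}$ over $\mathbb F$, with $1\le r\le j$.

Choose $l>nj$ and $u_1,\dots,u_l\in k$ such that $u_J=\sum_{i\in J}u_i$ is nonzero for every nonempty $J\subseteq\{1,\dots,l\}$. The element
$$s=-\sum_{J\ne\emptyset}(-1)^{|J|}[u_J^{-n}]\in\mathbb Z[D]$$
has augmentation $1$. It acts on $M^{\otimes r}$ through $-\sum_J(-1)^{|J|}(u_J^n)^{\otimes r}\in k^{\otimes r}$. This sum is zero, being an $l$-th finite difference of a polynomial map of degree $nr<l$.

So a power of $s$ kills $H_j(M;\mathbb F)$. Since $D$ is abelian, $s$ acts on $H_*(D;-)$ by its augmentation. The vanishing follows. ∎

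**Proposition 5.2.** *$H_q(\Gamma_m)\to H_q(\Gamma_{m+1})$ is an isomorphism for $q\le m-3$.*

*Proof.* Let $C(m)$ be the subcomplex of $C_*(m,0)$ in degrees $p\le m-1$. By Shapiro's lemma and Lemma 5.1, its hyperhomology spectral sequence has
$$E^1_{p,q}(m)=H_q(\Gamma_m;C_p(m))\cong H_q(\Gamma_{m-p}),\qquad0\le p\le m-1.$$
By Theorem 4.3, the abutment vanishes for $p+q\le m-3$.

Let $k^p$ denote the $k$-span of the last $p$ basis vectors. A frame $\sigma$ of length $l$ in $k^p$ is fixed by $\Gamma_{m-p}$. It therefore defines a map
$$\iota_\sigma:H_q(\Gamma_{m-p})\to H_q(\Gamma_m;C_l(m)).$$
The subgroup $SL_p(k)\subseteq\Gamma_m$ commutes with $\Gamma_{m-p}$, so $\iota_\sigma$ depends only on the $SL_p(k)$-orbit of $\sigma$. All faces of the standard basis of $k^p$ lie in one orbit. Hence $d^1:E^1_{p,q}\to E^1_{p-1,q}$ is the stabilization map for odd $p$ and is zero for even $p$.

We show by induction on $m$ that $d^r=0$ for $r\ge2$. For $m\le2$ there are at most two columns. For $m\ge3$, put $a=e_{m-1}$, $b=e_{m-1}+e_m$ and $c=e_m$. The formula
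$$\sigma\mapsto(\sigma,b,c)-(\sigma,a,c)+(\sigma,a,b)$$
defines a $\Gamma_{m-2}$-equivariant chain map $C_{p-2}(m-2)\to C_p(m)$.

The pairs $(b,c)$, $(a,c)$ and $(a,b)$ all have determinant $1$. So the induced map $E^1_{p-2,q}(m-2)\to E^1_{p,q}(m)$ is the identity of $H_q(\Gamma_{m-p})$ for $p\ge2$. By the description of $d^1$, it is also an isomorphism on $E^2$ in these columns. By induction, their classes support no further differentials. Columns $0$ and $1$ support none for degree reasons.

Thus $E^2_{p,q}(m+1)=0$ for $p+q\le m-2$. The groups $E^2_{0,q}(m+1)$ and $E^2_{1,q}(m+1)$ are the cokernel and kernel of the map in the statement. ∎

Let $N=\ker(GL_n(A)\to GL_n(k))$. By Lemma 4.1(1), $K_1(A)=k^\times$. Hence $A^\times=k^\times$ and $SL_\infty(A)=E_\infty(A)$. In particular,
$$N=\{(\nu_j):\nu_j\in SL_n(\Lambda),\ \ \nu_j(0)=\nu_{j+1}(1),\ \ \nu_j=1\text{ for }j\gg0\},$$
and $\Gamma_n(A)=N\rtimes\Gamma_n(k)$.

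**Theorem 5.3.** *$H_q(N)=0$ for $1\le q\le n-3$.*

*Proof.* By Lemma 4.1(1), $BSL_\infty(k)^+\to BSL_\infty(A)^+$ is a weak equivalence. Comparing the extensions with quotient $D$ shows that $\Gamma_\infty(k)\to\Gamma_\infty(A)$ is a homology isomorphism. Proposition 5.2 also holds over $k$, since $k$ is a retract of $A$. Therefore
$$H_q(\Gamma_n(k))\xrightarrow{\ \cong\ }H_q(N\rtimes\Gamma_n(k))\qquad(q\le n-3).\tag{1}$$

Next we show that $\Gamma_n(k)$ acts trivially on $H_*(N)$. By the choice of $D$, this group is generated by scalar matrices and elementary matrices $e_{ab}(\lambda)$. Scalars act trivially. A given homology class comes from $N\cap GL_n(A_r)$ for some $r$. Let
$$\chi=(\underbrace{1,\dots,1}_r,\ y,\ 0,0,\dots)\in A.$$
On $N\cap GL_n(A_r)$, conjugation by $e_{ab}(\lambda)$ agrees with conjugation by $e_{ab}(\lambda\chi)$. The latter matrix belongs to $N$, so the class is fixed.

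Suppose that $q\ge1$ is minimal with $H_q(N)\ne0$. The Hochschild–Serre spectral sequence of the split extension gives
$$H_q(N\rtimes\Gamma_n(k))\cong H_q(\Gamma_n(k))\oplus H_0(\Gamma_n(k);H_q(N)).$$
The last summand is $H_q(N)$, since the action is trivial. By (1), $q>n-3$. ∎

## 6. Proofs of the main results

Let $G$ be a connected reductive $k$-group, and let $\rho:\tilde G\to G$ be the map from the simply connected cover of its derived group. Conjugation lifts to an action of $G$ on $\tilde G$. Put
$$N_G(R)=\ker\big(G(R[y])\xrightarrow{\,y\mapsto0\,}G(R)\big).$$

**Lemma 6.1.** *For a regular $k$-algebra $R$, the map $\rho:N_{\tilde G}(R)\to N_G(R)$ is a $G(R)$-equivariant isomorphism.*

*Proof.* Equivariance is clear. By Galois descent, we may replace $k$ by a finite Galois extension and assume that $G$ is split. We have $R[y]^\times=R^\times$ and $\operatorname{Pic}R[y]=\operatorname{Pic}R$. Since $G/G^{\rm der}$ is a split torus, it follows that $N_G(R)=N_{G^{\rm der}}(R)$.

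The kernel $\mu$ of $\rho$ is a product of groups $\mu_l$. The Kummer sequence in the flat topology shows, in every characteristic, that
$$H^i_{\rm fppf}(R,\mu)\cong H^i_{\rm fppf}(R[y],\mu)\qquad(i=0,1).$$
The case $i=0$ gives injectivity. For $g\in N_G(R)$, the obstruction to lifting $g$ lies in $H^1_{\rm fppf}(R[y],\mu)$. It vanishes at $y=0$, so it vanishes. If $\tilde g$ is a lift, then $\tilde g\,\tilde g(0)^{-1}$ is a lift in $N_{\tilde G}(R)$. ∎

*Proof of Theorem A.* Here $\tilde G=SL_n$, and $G(R)$ acts componentwise on the group $N$ of Section 5. By Theorem 5.3, the inclusion $G(R)\to N\rtimes G(R)$ is an isomorphism on $H_q$ for $q\le n-3$. It has two retractions,
$$r_0(\nu,g)=g,\qquad r_1(\nu,g)=\rho(\nu_1(1))\,g.$$
They must therefore induce the same map on $H_q$.

By Lemma 6.1, $G(R[y])=N_{SL_n}(R)\rtimes G(R)$. The map $\nu\mapsto(\nu,1,1,\dots)$ gives a homomorphism $G(R[y])\to N\rtimes G(R)$. Its composites with $r_0$ and $r_1$ are the evaluations at $y=0$ and $y=1$. So these evaluations agree on $H_q$, for every regular $k$-algebra $R$.

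Apply this to $R[t]$, and precompose with $R[t]\to R[t][y]$, $t\mapsto ty$. We find that the identity of $H_q(G(R[t]))$ equals the map induced by $R[t]\to R\to R[t]$. Hence the split injection $H_q(G(R))\to H_q(G(R[t]))$ is surjective. Induction on $m$ finishes the proof for $G$.

For $E_n$, fact (F6) gives $\nu_j(1)\nu_j(0)^{-1}\in E_n(R)$ for all $\nu\in N$ and all $j$. Multiplying these elements gives $\nu_1(1)\in E_n(R)$. So $r_0$ and $r_1$ restrict to retractions $N\rtimes E_n(R)\to E_n(R)$. The group $E_n(R[y])$ maps into $N\rtimes E_n(R)$, and the same argument applies. ∎

*Proof of Corollary B.* Part (1) follows from Theorem A and Suslin's stability theorem, which says that $H_q(GL_n(k))\cong H_q(GL_\infty(k))$ for $n\ge q$; see [NS].

For (2), let $X=|BE_n(R[\Delta^\bullet])|$. It is simply connected, because the simplicial group $E_n(R[\Delta^\bullet])$ is connected. Consider the spectral sequence
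$$E^1_{p,j}=H_j(E_n(R[\Delta^p]))\Rightarrow H_{p+j}(X).$$
By Theorem A, its rows $j\le n-3$ come from constant simplicial abelian groups. So $BE_n(R)^+\to X$ is a homology isomorphism through degree $n-3$ and is surjective on homology in degree $n-2$. Both spaces are simply connected, so the map is an isomorphism on $\pi_q$ for $q\le n-3$.

The space $BE_n(R)^+$ is the universal cover of $BGL_n(R)^+$. By (F6), $E_n(R[\Delta^\bullet])$ is the identity component of $GL_n(R[\Delta^\bullet])$, and the group of components is $K_{1,n}(R)$. This proves $K_{q,n}(R)\cong\pi_{q-1}GL_n(R[\Delta^\bullet])$, naturally in $R$. The right side is homotopy invariant, since $R[\Delta^\bullet]\to R[t][\Delta^\bullet]$ is a homotopy equivalence of simplicial rings. ∎

*Proof of Theorem C.* We use the reduction of [W1, §2], with Lemma 6.1 replacing the step that restricts the characteristic. Put $N'=N_{\tilde G}(k)=N_G(k)$, $\mu=\ker\rho$, and $Q=\tilde G(k)/\mu(k)$. Then $Q$ is a normal subgroup of $G(k)$.

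Wendt's theorem [W1, Theorem 1.1] applies to $\tilde G$, whose fundamental group is trivial. It says that $\tilde G(k)\to N'\rtimes\tilde G(k)$ is a homology isomorphism. The group $\mu(k)$ is central in both. Hence $BQ\to B(N'\rtimes Q)$ is a map over $K(\mu(k),2)$ that induces a homology isomorphism on homotopy fibres. By the Serre spectral sequence, it is itself a homology isomorphism.

Finally, $G(k)$ and $G(k[t])=N'\rtimes G(k)$ contain $Q$ and $N'\rtimes Q$ as normal subgroups, with the same quotient $G(k)/Q$. Comparing the Hochschild–Serre spectral sequences proves the theorem. ∎
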